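\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qu}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dH}{\dim_{\mathcal{H}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\W}{WF}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-involutive gaps and pluriharmonic measures]{Non-involutive gaps and the Hausdorff dimension of pluriharmonic measures}
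\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $k$--dimensional gap in the wave front set of a measure forces its Hausdorff dimension to be at least $k$. We show that this estimate improves strictly when the gap comes from an equation which is elliptic along a non-involutive field of planes. On the complex sphere $S^{2n-1}$ we determine for which spectral neighbourhoods of the axes the known bound $2n-2$ is sharp. It is not sharp for pluriharmonic measures. Their least dimension is attained and equals $2n-1-\gamma_n$, where $\gamma_n$ is an entropy constant satisfying $c/(n\log^2 n)\le\gamma_n<1/n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper continues the study of the way in which the wave front set limits the singularities of a measure, carried out by Ayoush and Wojciechowski \cite{AW} on the basis of \cite{Br} and \cite{RW}. Measures are complex unless stated otherwise. We write $\dH(\mu)$ for the infimum of the Euclidean Hausdorff dimensions of Borel sets $E$ with $\mu(E)\ne0$. Theorem 1.4 in \cite{AW} gives $\dH(\mu)\ge k$ whenever, at almost every point, $\W(\mu)$ misses a conic neighbourhood of a $k$--dimensional subspace, called a gap. Surface measures show that no better bound follows from this assumption. We prove that the bound does improve if the gap is produced by an equation and twists from point to point.

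\begin{definition}
Let $V$ be a smooth field of $k$--planes on an open set $\Omega\subset\R^{k+l}$, where $k,l\ge1$. Give weight $1$ to smooth vector fields tangent to $V$, and weight $2$ to arbitrary ones. A differential operator $D$ of order $m\ge1$ is \emph{elliptic along $V$} if
\begin{enumerate}
\item it is locally a sum, with smooth complex coefficients, of products of vector fields of total weight at most $m$;
\item its principal symbol is non-zero at each covector which does not annihilate $V$.
\end{enumerate}
We call $V$ \emph{non-involutive} at $a$ if the bracket of some two fields tangent to $V$ does not lie in $V_a$.
\end{definition}

\begin{thm}\label{general}
Let $D$ be elliptic along $V$, and let $V$ be non-involutive at each point of a compact set $F\subset\Omega$. There is $c>0$, depending only on $D$ and $F$, such that every Radon measure $\mu$ with $D\mu=0$ satisfies
\[
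|\mu|(E)=0\quad\text{for all Borel sets } E\subset F \text{ with } \dH E<k+c .
\]
\end{thm}

Here $\W(\mu)$ lies in the annihilator $V^\perp$, so \cite{AW} gives this statement with $c=0$. Related estimates for constrained measures can be found in \cite{ADHR} and \cite{Sto}, and a microlocal description of singular parts in \cite{BB}. The gain above is due to the failure of the Frobenius condition, an obstruction which was studied for currents in \cite{AMS}. Neither the equation nor non-involutivity can be dropped (Examples \ref{ex1} and \ref{ex2}).

We turn to the unit sphere $S\subset\C^n$, $n\ge2$, with its invariant probability measure $\sigma$. Let $H(p,q)$ be the space of spherical harmonics of bidegree $(p,q)$ (\cite{Rud}, Chapter 12). The set $\spec(\mu)$ consists of those $(p,q)$ for which the projection of $\mu$ onto $H(p,q)$ is non-zero.

\begin{definition}
For a non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$, let $M_\omega$ be the class of measures on $S$ such that $\min(p,q)\le\omega(p+q)$ for all $(p,q)\in\spec(\mu)$.
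\end{definition}

Up to finitely many points of the spectrum, the hypothesis of Corollary 1.8 in \cite{AW} is that $\mu\in M_\omega$ with $\omega(t)=\kappa t$ and $\kappa<1/2$. Its conclusion is $\dH(\mu)\ge2n-2$, and Question 4.4 there asks whether this is sharp. The answer depends only on whether $\omega$ is bounded.

\begin{thm}\label{dich}
\begin{enumerate}
\item[(a)] If $\omega\le d$, then $\dH(\mu)\ge2n-2+c(n,d)$ for all $\mu\in M_\omega$, where $c(n,d)>0$.
\item[(b)] If $\omega$ is unbounded, however slowly it grows, then $M_\omega$ contains a probability measure $\mu$ with $\dH(\mu)=2n-2$, carried by a set of dimension $2n-2$.
\end{enumerate}
\end{thm}

Part (a) covers the $d$--pluriharmonic measures of \cite{Do1}. It also removes the positivity assumption from Corollary 1.9 in \cite{AW}:

\begin{cor}
If $\min(p,q)$ is bounded on $\spec(\mu)$, then $\mu$ vanishes on all Borel sets of $\sigma$--finite $\HH^{2n-2}$ measure.
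\end{cor}

The case $\omega=0$ is that of pluriharmonic measures. For them the bound $2n-2$ goes back to Aleksandrov \cite{Ale}, and its sharpness is recorded as an open problem by Doubtsov (\cite{Do2}, Section 4.1). We identify the optimal bound.

\begin{definition}
Let $\cP$ be the set of positive pluriharmonic functions $u$ on the unit ball $\B\subset\C^n$ with $u(0)=1$. For $0\le r<1$ put
\[
\Ent_r(u)=\int_S u(r\xi)\log u(r\xi)\,d\sigma(\xi),\qquad \cE(r)=\max_{u\in\cP}\Ent_r(u).
\]
\end{definition}

\begin{thm}\label{pluri}
The limit $\gamma_n=\lim_{r\to1}\cE(r)/\log\frac1{1-r^2}$ exists, and the following hold.
\begin{enumerate}
\item[(a)] Every pluriharmonic measure satisfies $\dH(\mu)\ge2n-1-\gamma_n$.
\item[(b)] Some pluriharmonic probability measure is carried by a set of dimension $2n-1-\gamma_n$.
\item[(c)] With an absolute constant $c>0$,
\[
\frac{c}{n\log^2n}\le\gamma_n<\frac1n .
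\]
\end{enumerate}
\end{thm}

Thus every pluriharmonic measure has dimension greater than $2n-1-\frac1n$, for instance greater than $5/2$ on $S^3$. The largest possible codimension is $n^{-1+o(1)}$. We do not find the numerical value of $\gamma_n$, and the constants in Theorems \ref{general} and \ref{dich}(a) come from compactness.

Several ideas in the proofs are borrowed. The decomposition of pluriharmonic measures into slices is due to Aleksandrov \cite{Ale}, and it is used for dimension estimates in \cite{Do2}. Roginskaya \cite{Rog} showed that the Euclidean and Kor\'anyi dimension scales are rigidly linked for these measures. Our random walk is a version of Furstenberg's CP--chains \cite{Fur} and of the local entropy averages of \cite{HS}. The constructions are modifications of Riesz products, in the spirit of \cite{Do1}. They use polynomials of Ryll--Wojtaszczyk type \cite{RyW}, which we obtain by Gluskin's method \cite{Glu}.

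\section{Slices and their properties}\label{slices}

In this section $D$ and $V$ are as in Theorem \ref{general}. We work near a small closed ball $F'$ on which $V$ is non-involutive. In suitable linear coordinates $a=(y,t)\in\R^k\times\R^l$ the field $V$ is spanned by $X_i=\partial_{y_i}+\beta_i(a)\cdot\partial_t$, $1\le i\le k$, and
\[
D=\sum_{|\alpha|+2|\alpha'|\le m}b_{\alpha\alpha'}X^\alpha\partial_t^{\alpha'}.
\]
Let $\beta$ be the matrix with columns $\beta_i$. Define
\[
\Phi_{a,r}(x,s)=a+(rx,\ r\beta(a)x+r^2s),\qquad Q_R=\{|x|<R,\ |s|<R^2\},
\]
and call $B(a,r)=\Phi_{a,r}(Q_1)$ a ball. Its volume is a constant times $r^{k+2l}$. Since $\beta$ is Lipschitz, there is $A_0\ge2$ such that for small radii
\begin{equation}\label{engulf}
B(a,r)\cap B(a',r')\ne\emptyset,\ \ r'\le2r\quad\Longrightarrow\quad B(a',r')\subset B(a,A_0r).
\end{equation}
In particular, fixed dilates of disjoint balls of equal radii have bounded overlap.

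Let $D_{a,r}$ be the operator $r^mD$ written in the coordinates $(x,s)$. In these coordinates $r^2\partial_t=\partial_s$ and $rX_i=\partial_{x_i}+r^{-1}(\beta_i\circ\Phi_{a,r}-\beta_i(a))\cdot\partial_s$. Hence, as $r\to0$, the coefficients of $D_{a,r}$ converge in $C^\infty_{\rm loc}$, uniformly in $a\in F'$, to those of the \emph{model operator}
\[
D_{a,0}=\sum_{|\alpha|+2|\alpha'|=m}b_{\alpha\alpha'}(a)(X^a)^\alpha\partial_s^{\alpha'},\qquad X^a_i=\partial_{x_i}+\sum_jx_j(X_j\beta_i)(a)\cdot\partial_s .
\]
It is elliptic along the span of the $X_i^a$, and some $[X^a_i,X^a_j]$ is a non-zero constant field in the $s$--directions. The model has its own maps $\Phi$ and its own balls, which also satisfy \eqref{engulf}. Since the coefficients of $X^a_i$ are linear in $x$, these maps preserve the equation $D_{a,0}\lambda=0$.

\begin{lem}\label{smooth}
Fix $R>0$ and $\phi\in C_c^\infty(\{|s|<R^2\})$. Let $a\in F'$, let $r\ge0$ be small, and let $\lambda$ be a finite measure on $Q_R$ with $D_{a,r}\lambda=0$. Then the projection of $\phi(s)\lambda$ to the variable $x$ has a smooth density $\lambda_x(\phi)$. On compact sets each of its derivatives is bounded by $C|\lambda|(Q_R)$, with $C$ independent of $a,r,\lambda$.
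\end{lem}

\begin{proof}
This is the usual proof of microlocal ellipticity (\cite{Hor}, Theorem 8.3.1). Let $b$ be the principal symbol of the transpose ${}^tD_{a,r}$ at the covector $(-\xi,0)$, so that $|b|\ge c|\xi|^m$. For $|\xi|\ge1$,
\[
{}^tD_{a,r}(e^{-ix\cdot\xi}\psi/b)=e^{-ix\cdot\xi}(\psi-R_\xi\psi),
\]
where $R_\xi$ is a differential operator whose coefficients are $O(1/|\xi|)$ with all derivatives. Given a cutoff $f(x)$, take $\psi=\sum_{j<J}R_\xi^j(f\phi)$. We get
\[
\int e^{-ix\cdot\xi}f\phi\,d\lambda=\int e^{-ix\cdot\xi}R_\xi^J(f\phi)\,d\lambda=O(|\xi|^{-J})\,|\lambda|(Q_R)
\]
for each $J$.
\end{proof}

It follows that $\lambda$ vanishes on subsets of $E\times\R^l$ when $E$ is Lebesgue null. By disintegration, the slice $\lambda_x$ is a measure for almost every $x$, and $|\lambda|=\int|\lambda_x|\,dx$. The same applies to solutions of $D\mu=0$.

For positive solutions of model equations more is true. Every $\lambda_x$ is a positive measure, depends weakly continuously on $x$, and has locally uniformly bounded mass. Moreover, let $a_j\to a$, and let positive solutions $\lambda^j$ of $D_{a_j,0}\lambda^j=0$ with bounded masses converge weakly to $\lambda$. Then $D_{a,0}\lambda=0$ and, by the Arzel\`a--Ascoli theorem,
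\begin{equation}\label{conv}
\lambda^j_x\to\lambda_x\quad\text{weakly, for every } x .
\end{equation}

\begin{lem}\label{slicing}
Let $\mu=\int\mu_y\,dy$ be a positive measure on $\R^k\times\R^l$ and let $c>0$. If $\mu_y(\{|t'-t|<\delta\})=O(\delta^c)$ as $\delta\to0$ for $\mu$--almost every $(y,t)$, then $\dH(\mu)\ge k+c$.
\end{lem}

\begin{proof}
If $\dH E<k+c$, then almost every slice $E_y$ has dimension less than $c$ (\cite{Mat}, Theorem 7.7). Hence $\mu_y(E_y)=0$ for almost every $y$.
\end{proof}

The next lemma is the only place where non-involutivity is used.

\begin{lem}\label{atoms}
If $\lambda\ge0$ and $D_{a,0}\lambda=0$ in $Q_R$, then almost every $\lambda_x$ has no atoms.
\end{lem}

\begin{proof}
Suppose not. Then for some $\epsilon>0$ and $R'<R$ the compact set $\Sigma=\{(x,s)\in\overline{Q}_{R'}:\lambda_x(\{s\})\ge\epsilon\}$ projects onto a set of positive measure in $\R^k$. Fix $R''\in(R',R)$. By dominated convergence,
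\[
N(\tau)=\int_{|x|<R''}(\lambda_x\times\lambda_x)\{|s|,|s'|<R''^2,\ 0<|s-s'|<\tau\}\,dx\to0\quad(\tau\to0).
\]
For small $\varrho$ take a maximal disjoint family of model balls of radius $\varrho$ centred in $\Sigma$. Their $A_0$--dilates cover $\Sigma$, so there are at least $c\varrho^{-k}$ of them. Transport $\varrho^{-k}\lambda$ from each ball to $Q_1$ by the corresponding map $\Phi^{-1}$. This preserves the masses of slices. We obtain positive solutions $\lambda^i$ on $Q_1$ with uniformly bounded masses, such that $\lambda^i_0(\{0\})\ge\epsilon$ and
\[
\sum_i\int_{|x|<1}(\lambda^i_x\times\lambda^i_x)\{s\ne s'\}\,dx\le\varrho^{-k}N(2\varrho^2).
\]
One of the summands is therefore $O(N(2\varrho^2))$. Choose it for each $\varrho$, and pass to a weak limit $\lambda'$ along a sequence $\varrho\to0$.

By \eqref{conv} and Fatou's lemma, $\lambda'_0(\{0\})\ge\epsilon$ and almost every $\lambda'_x$ has at most one point in its support. By weak continuity this holds for every $x$, and near $x=0$ we have $\lambda'_x=g(x)\delta_{h(x)}$ with $g>0$ and $h(x)\to0$ as $x\to0$. If $\phi=1$ near $0$, then $g=\lambda'_x(\phi)$ and $gh=\lambda'_x(s\phi)$ for small $x$, so $g$ and $h$ are smooth.

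Every non-zero conormal to the graph of $h$ thus belongs to $\W(\lambda')$. It is then characteristic for $D_{a,0}$, and so it annihilates all $X_i^a$. Hence these fields, and with them their brackets, are tangent to the graph. This is impossible, as one bracket is a non-zero field in the $s$--directions.
\end{proof}

Put $R=2A_0^2$ and $A=A_0R$.

\begin{lem}\label{gain}
There are $K\ge 2$ and $\kappa,r_*>0$ with the following property. Let $D\mu=0$, $a\in F'$, $r\le r_*$ and $M=|\mu|(B(a,Ar))$. Suppose that for some unimodular constant $\theta$ the variation of $\mu-\theta|\mu|$ on $B(a,Rr)$ is at most $\kappa M$. Then, for any disjoint balls $B(a_i,r/K)$ with $a_i\in B(a,A_0r)$,
\[
\sum_i|\mu|(B(a_i,Ar/K))^2\le\tfrac14K^{-k}M^2 .
\]
\end{lem}

\begin{proof}
Consider the compact set of pairs $(a,\lambda)$, where $a\in F'$ and $\lambda$ is a positive solution of $D_{a,0}\lambda=0$ on $Q_R$ of mass at most $1$. Put
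\[
J(\lambda,\tau)=\int_{|x|\le R/2}(\lambda_x\times\lambda_x)\{|s|,|s'|\le R^2/4,\ |s-s'|\le\tau\}\,dx .
\]
By \eqref{conv} and Lemma \ref{smooth}, this is upper semicontinuous in $(a,\lambda)$. By Lemma \ref{atoms} it decreases to $0$ as $\tau\to0$. Dini's theorem shows that the convergence is uniform.

Take disjoint model balls $B(q_i,1/K)$ with $q_i\in\overline Q_{A_0}$. For large $K$ their $2A$--dilates lie in $Q_{R/2}$, and they have bounded overlap. The Cauchy--Schwarz inequality in $x$ gives
\begin{equation}\label{model}
\sum_i\lambda(B(q_i,2A/K))^2\le CK^{-k}J(\lambda,8A^2K^{-2})\le\tfrac18K^{-k},
\end{equation}
provided that $K$ is large enough. Fix such a $K$.

If no $\kappa,r_*$ work, take counterexamples with $\kappa,r\to0$, and transport $\bar\theta\mu/M$ to $Q_R$ by $\Phi_{a,r}^{-1}$. Along a subsequence the points $a$ converge, and these measures and their variations converge weakly to one positive solution $\lambda$ of a model equation, of mass at most $1$. The number of balls is bounded in terms of $K$. So we may also assume that the transported balls converge to disjoint model balls $B(q_i,1/K)$. In the limit we contradict \eqref{model}.
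\end{proof}

\section{Entropy and its properties}

We recall some facts from \cite{Rud}, Chapters 2--4. Put $h(z)=-\log(1-|z|^2)$, and write $h(r)$ for its value at $|z|=r$. The involutive automorphism $\varphi_a$ of $\B$ which exchanges $0$ and $a$ satisfies
\begin{equation}\label{mob}
h(\varphi_a(b))=h(a)+h(b)+2\log|1-\langle a,b\rangle| .
\end{equation}
Let $P(z,\zeta)=(1-|z|^2)^n|1-\langle z,\zeta\rangle|^{-2n}$ and $P[\nu](z)=\int P(z,\zeta)\,d\nu(\zeta)$. The class of functions $v=P[\nu]$ with $\nu\ge0$ is invariant under automorphisms. Its members have the mean value property on spheres centred at $0$, and those with $v(0)=1$ form a compact family. Bounding the kernel and using invariance, we get Harnack's inequality
\begin{equation}\label{harnack}
|\log v(a)-\log v(b)|\le n\big(h(\varphi_a(b))+\log4\big).
\end{equation}
A measure $\mu$ is pluriharmonic exactly when $P[\mu]$ is a pluriharmonic function. The set $\cP$ is compact, and consists of the functions $P[\mu]$ with $\mu$ a pluriharmonic probability measure.

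Fix $\rho\in(0,1)$. Under a probability $\PP$, let $\xi_1,\xi_2,\dots$ be independent with law $\sigma$, and set
\[
g_j=\varphi_{\rho\xi_1}\circ\dots\circ\varphi_{\rho\xi_j},\qquad Z_j=g_j(0),\qquad g_0=\mathrm{id}.
\]
Given a probability measure $\nu$ on $S$ and $v=P[\nu]$, define a law $\QQ$ of $(\zeta,\xi_1,\xi_2,\dots)$ as follows. The point $\zeta$ has law $\nu$, and given $\zeta$, the vector $(\xi_1,\dots,\xi_j)$ has density $P(Z_j,\zeta)$ with respect to $\PP$. This is consistent by the mean value property. If $\zeta$ is integrated out, the density becomes $v(Z_j)$. Hence, given $\xi_1,\dots,\xi_j$, the point $\xi_{j+1}$ has density $v_j(\rho\xi)$, where
\[
v_j=v\circ g_j/v(Z_j).
\]
The increment $\log v(Z_{j+1})-\log v(Z_j)=\log v_j(\rho\xi_{j+1})$ is bounded and has conditional mean $\Ent_\rho(v_j)$. Rotating all $\xi_j$ by one unitary map rotates all $Z_j$, so the $\PP$--law of the walk is rotation invariant. Therefore
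\begin{equation}\label{chain}
\E_\QQ\sum_{j<J}\Ent_\rho(v_j)=\E_\QQ\log v(Z_J)=\E_\PP\Ent_{|Z_J|}(v).
\end{equation}

\begin{lem}\label{walk}
We have $h(Z_j)/j\to h(\rho)$ almost surely for both $\PP$ and $\QQ$. Moreover, $\QQ$--almost surely:
\begin{enumerate}
\item[(a)] the quotients $\log v(r\zeta)/h(r)$, as $r\to1$, and $(Jh(\rho))^{-1}\sum_{j<J}\Ent_\rho(v_j)$, as $J\to\infty$, have the same upper and lower limits;
\item[(b)] $P[\eta](Z_j)/v(Z_j)\to0$, for any fixed $\eta\ge0$ singular with respect to $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g_j=\varphi_{Z_j}\circ U$ with $U$ unitary. By \eqref{mob}, the increments of $h(Z_j)$ are bounded and have conditional $\PP$--mean $h(\rho)$. The law of large numbers for martingales gives the first claim for $\PP$. By rotation invariance, the sequence $(|Z_j|)$ has the same law under $\QQ$.

(a) The same law of large numbers gives $\log v(Z_J)=\sum_{j<J}\Ent_\rho(v_j)+o(J)$. Given $\zeta$ and $|Z_j|=r$, we have $Z_j=r\xi$, where $\xi$ has density $P(r\xi,\zeta)$. By \eqref{mob} and \cite{Rud}, Proposition 1.4.10, the conditional mean of $\exp(\frac12h(\varphi_{r\zeta}(Z_j)))$ is
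\[
\int_S\frac{|1-r^2\langle\xi,\zeta\rangle|}{1-r^2}P(r\xi,\zeta)\,d\sigma(\xi)\le2\int_S\frac{(1-r^2)^{n-1}\,d\sigma(\xi)}{|1-r\langle\xi,\zeta\rangle|^{2n-1}}\le C .
\]
The Borel--Cantelli lemma and \eqref{harnack} give $\log v(Z_j)=\log v(|Z_j|\zeta)+O(\log j)$. Finally, if $j=\lfloor h(r)/h(\rho)\rfloor$, then $h(r)-h(Z_j)=o(j)$. So $\log v(r\zeta)=\log v(|Z_j|\zeta)+o(j)$, again by \eqref{harnack}.

(b) Put $w=P[\eta]$. The quotient is a non-negative $\QQ$--martingale, so it converges. The $\QQ$--mean of its minimum with $1$ is $\E_\PP\min(v,w)(Z_j)$. It suffices to check that $\int\min(v,w)(r\xi)\,d\sigma(\xi)\to0$ as $r\to1$. For any continuous $f\colon S\to[0,1]$ the upper limit is at most $\int f\,d\nu+\int(1-f)\,d\eta$, and this can be made arbitrarily small.
\end{proof}

\begin{lem}\label{upper}
The limit $\gamma_n$ exists, equals $\inf_\rho\cE(\rho)/h(\rho)$, and is less than $1/n$.
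\end{lem}

\begin{proof}
Let $u\in\cP$. Then all $u_j$ lie in $\cP$. Also $\Ent_r(u)$ is non-negative and non-decreasing in $r$, since $u\log u$ is subharmonic. So \eqref{chain} gives $\PP(|Z_J|\ge r)\,\cE(r)\le J\cE(\rho)$. For $J=\lceil(1+\epsilon)h(r)/h(\rho)\rceil$ the probability tends to $1$ as $r\to1$. Hence $\limsup_{r\to1}\cE(r)/h(r)\le\cE(\rho)/h(\rho)$ for each $\rho$, which proves the first two claims.

By compactness of $\cP$, it remains to show that $\Ent_r(u)<h(r)/n$ for $u\in\cP$ and $0<r<1$. The invariant Laplacian
\[
L=(1-|z|^2)\sum_{i,j}(\delta_{ij}-z_i\bar z_j)\partial_i\bar\partial_j
\]
satisfies $Lh=n$. Write $u=\re\frac{1+F}{1-F}$, where $F$ is holomorphic, $|F|<1$ and $F(0)=0$. With $\mathcal RF=\sum z_j\partial_jF$ we have
\begin{equation}\label{schwarz}
\frac{L(u\log u)}{u}=\frac{(1-|z|^2)(|\partial F|^2-|\mathcal RF|^2)}{(1-|F|^2)^2}\le1 .
\end{equation}
At the origin the inequality is the Schwarz lemma, and elsewhere it follows by invariance. Averaging over rotations, we see that the radial function $\Psi(z)=h(z)/n-\Ent_{|z|}(u)$ satisfies $L\Psi\ge0$ and $\Psi(0)=0$. If $\Psi\le0$ on the sphere of radius $r$, then $\Psi=0$ inside it by the strong maximum principle. Then equality holds in \eqref{schwarz} near $0$. Polarizing this real analytic identity, we get
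\[
(1-\langle z,w\rangle)\Big(\sum_j\partial_jF(z)\overline{\partial_jF(w)}-\mathcal RF(z)\overline{\mathcal RF(w)}\Big)=\big(1-F(z)\overline{F(w)}\big)^2 .
\]
After a rotation, $\partial F(0)=e_1$. Taking $w=0$ gives $\partial_1F=1$, so $F=z_1+G(z_2,\dots,z_n)$, where $G$ and $\partial G$ vanish at $0$. Taking $w=te_1$ with $t$ real gives
\[
(1-tz_1)(1-t\,\mathcal RF(z))=(1-tF(z))^2 .
\]
Comparing the factors of these polynomials in $t$, we find $F=z_1$. But for this function the quotient in \eqref{schwarz} is $(1-|z|^2)/(1-|z_1|^2)$, which is not identically $1$ when $n\ge2$.
\end{proof}

For the lower bound on $\gamma_n$ we need two lemmas, in which all constants are absolute. For a holomorphic polynomial $f$, let $f^{(m)}$ be the homogeneous part of degree $m$ of $f(1,z')$, $z'\in\C^{n-1}$. If $\deg f\le J$ and $|f|\le1$ on $S$, then $|f(z)|\le|z|^J$ for $|z|\ge1$. Cauchy's estimate on $|z'|^2=m/J$ gives
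\begin{equation}\label{cauchy}
\max_{|z'|=1}|f^{(m)}|\le(eJ/m)^{m/2},\qquad m\ge1 .
\end{equation}

\begin{lem}\label{flat}
For each $M\ge1$ there is $G\in H(M,0)$ with $|G|\le1$ on $S$ and $\int|G|^2d\sigma\ge c/(n\log n)$.
\end{lem}

\begin{proof}
Suppose that $G\in H(M,0)$ and $\max_S|G|=|G(e_1)|=1$. By \eqref{cauchy}, $|G(1,z')|\ge0.7$ for $|z'|\le1/(8\sqrt M)$. Choose points $\zeta_1,\dots,\zeta_I\in S$ whose complex lines form a maximal $1/(16\sqrt M)$--separated set for the angle. By the preceding remark, $\max_S|G|\le2\max_i|G(\zeta_i)|$ for all $G\in H(M,0)$. A cap of lines of radius $\alpha$ has measure $\sin^{2n-2}\alpha$, and $d=\dim H(M,0)\ge(M/n)^{n-1}$. Hence $I\le(CM)^{n-1}\le(Cn)^nd$.

Let $G=d^{-1/2}\sum x_jG_j$, where $(G_j)$ is an orthonormal basis and the $x_j$ are independent standard complex Gaussians. Each $G(\zeta_i)$ is a standard complex Gaussian. \v Sid\'ak's inequality \cite{Sid} says that, for a centred real Gaussian vector, the probability of a symmetric box is at least the product of the probabilities of its sides. Thus the real and imaginary parts of all $G(\zeta_i)$ lie in $[-t,t]$ with probability at least $(1-e^{-t^2})^{2I}$. This is at least $e^{-d}$ when $t^2=C'n\log n$. On the other hand, by Chernoff's bound, $\sum|x_j|^2\le d/10$ has probability at most $(e^{0.9}/10)^d<e^{-d}$. So some $G$ satisfies $\max_S|G|\le2\sqrt2\,t$ and $\int|G|^2d\sigma\ge1/10$.
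\end{proof}

For an integer $N\ge2$, call a holomorphic polynomial $f$ \emph{$N$--admissible} if $\deg f\le N$, $f(0)=1$, and $\re f>0$ for $|z|^2<N/(N-1)$.

\begin{lem}\label{step}
There is an integer $C_0$ such that for each $N$--admissible $f$ there is a $C_0n^4N$--admissible $\tilde f$ for which $U=\re f$ and $\tilde U=\re\tilde f$ satisfy
\[
\int_S\tilde U\log\tilde U\,d\sigma\ge\int_SU\log U\,d\sigma+\frac{c}{n\log n}.
\]
\end{lem}

\begin{proof}
Let $M=C_1n^4N$ with a large integer $C_1$, and take $G$ from Lemma \ref{flat}. Averaging over rotations of $G$, we may assume that $\int U|G|^2d\sigma\ge c/(n\log n)$. We shall approximate $UG$ by a holomorphic polynomial. Let $f=\sum f_j$ be the homogeneous expansion. Let $f_j^*(\partial)$ be obtained from $f_j$ by conjugating the coefficients and replacing $z$ by $\partial$. Define
\[
T=\sum_{j\le N}\frac{(M-j)!}{M!}f_j^*(\partial)G,\qquad W=\frac{fG+T}2 .
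\]
Then $\deg W\le M+N$ and $W(0)=0$. This construction commutes with unitary changes of variables, so pointwise estimates need only be checked in the direction $e_1$.

The Schwarz--Pick inequality in the ball $|z|^2<N/(N-1)$ gives
\[
|f(\zeta)-f(e_1)|\le4U(e_1)(1+N|1-\zeta_1|)^2,\qquad\zeta\in S .
\]
The polynomial $q(z_1)=(N^{-1}\sum_{i<N}z_1^i)^2$ satisfies $|q(\zeta_1)|\le\min(1,2/(N|1-\zeta_1|))^2$. Therefore
\begin{equation}\label{peak}
|(f-f(e_1))q|\le36U(e_1),\qquad U|q|\le37U(e_1)\qquad\text{on } S .
\end{equation}
Since $q(1)=1$, \eqref{cauchy} yields $\max_{|z'|=1}|f^{(m)}|\le36U(e_1)(3eN/m)^{m/2}$ for $m\ge1$. Expanding $f_j$ and $G$ in powers of $z_1$, we find
\[
T(e_1)=\overline{f(e_1)}G(e_1)+\sum_{m=1}^N\frac{(M-m)!}{M!}\,(f^{(m)})^*(\partial)G^{(m)} .
\]
The number $(f^{(m)})^*(\partial)G^{(m)}$ is the scalar product of $G^{(m)}$ and $f^{(m)}$ in $L^2(S^{2n-3})$, multiplied by $(n-1)n\cdots(n+m-2)\le(mn)^m$. Also $M!/(M-m)!\ge(M/e)^m$. By \eqref{cauchy} for $G$, the $m$th term is at most $36U(e_1)(e^2n\sqrt{3N/M})^m$. Summing, we obtain
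\begin{equation}\label{approx}
|W-UG|\le\frac{C}{n\sqrt{C_1}}\,U\quad\text{on } S .
\end{equation}
If $C_1$ is large, it follows that $|W|\le2U$ on $S$ and $\int|W|^2U^{-1}d\sigma\ge c'/(n\log n)$.

Put $N'=2M$ and $R^2=N'/(N'-1)$. The polynomial $Wq$ has degree at most $N'$, and by \eqref{peak} it is bounded on $S$ by $74U(e_1)$. As $q(R)\ge1$ and $R^{N'}\le2$, we get $|W(Re_1)|\le148U(e_1)$. Since $N'\ge4N$, Harnack's inequality in a disc gives $U(e_1)\le2U(Re_1)$. Thus $|W|\le296U$ on the sphere of radius $R$. By the minimum principle, $f+\theta W/300$ is $N'$--admissible for every unimodular $\theta$.

For $\theta=1$ or $\theta=i$, the function $w=\re(\theta W)/300$ satisfies $\int w^2U^{-1}d\sigma\ge c''/(n\log n)$. For $|w|\le U$ the mean of the two numbers $(U\pm w)\log(U\pm w)$ is at least $U\log U+w^2/(2U)$. Hence one of the polynomials $f\pm\theta W/300$ is as required.
\end{proof}

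\section{Proofs}

\begin{proof}[Proof of Theorem \ref{general}]
By compactness it suffices to work on a ball $F'$ as in Section \ref{slices}. Let $\theta=d\mu/d|\mu|$. By \eqref{engulf} and Vitali's covering argument, the maximal operator $\eta\mapsto\sup_r\eta(B(a,r))/|\mu|(B(a,A_0r))$, taken over small $r$, is of weak type $(1,1)$ with respect to $|\mu|$. Approximating $\theta$ by continuous functions, we get
\[
\int_{B(a,r)}|\theta-\theta(a)|\,d|\mu|=o\big(|\mu|(B(a,A_0r))\big)\quad\text{for $|\mu|$--almost every } a .
\]
Let $G$ be the set of $a\in F'$ at which the hypothesis of Lemma \ref{gain} holds for all $r\le r_0$. As $r_0\to0$, these sets exhaust $|\mu|$--almost all of $F'$.

Put $r_j=r_0K^{-j}$. Choose a maximal set $N_j\subset G$ for which the balls $B(a,r_j)$, $a\in N_j$, are disjoint, and let
\[
S_j=\sum_{a\in N_j}|\mu|(B(a,Ar_j))^2 .
\]
For each $a'\in G$ there is $a\in N_j$ with $B(a',r_j)\subset B(a,A_0r_j)$. So Lemma \ref{gain} gives $S_{j+1}\le\frac14K^{-k}S_j$. Consequently, the set of $a'\in G$ with $|\mu|(B(a',r_j))>2^{-j}K^{-kj}$ has outer $|\mu|$--measure at most $2^jK^{kj}S_j\le2^{-j}S_0$. Define $c$ by $K^{2c}=2$. By the Borel--Cantelli lemma,
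\[
|\mu|(B(a,r))=O(r^{k+2c})\quad\text{for $|\mu|$--almost every } a=(y,t)\in F' .
\]

Let $\phi\ge0$ be smooth, radially non-increasing, supported in $\{|s|<1\}$, and equal to $1$ for $|s|\le1/2$. Apply Lemma \ref{smooth} at $x=0$ to the image of $\mu$ under $\Phi_{a,r}^{-1}$. With $\delta=r^2$ this gives
\[
\Big|\int\phi\Big(\frac{t'-t}\delta\Big)d\mu_y(t')\Big|\le Cr^{-k}|\mu|(B(a,r))=O(\delta^c).
\]
The function $\phi$ is a mixture of indicators of centred balls. So, by the Besicovitch differentiation theorem, for $|\mu_y|$--almost every $t$ and small $\delta$ the left side is at least $\frac12|\mu_y|(\{|t'-t|<\delta/2\})$. Lemma \ref{slicing}, applied to the restriction of $|\mu|$ to $F'$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}(a)]
Let $V$ be the field of complex tangent spaces of $S$. It has rank $2n-2$ and is non-involutive everywhere. Let $Tf(z)=\frac1i\frac d{dt}f(e^{it}z)|_{t=0}$, and let $\cL=-\Delta_S-T^2$ be the sub-Laplacian, which is elliptic along $V$. On $H(p,q)$ we have
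\begin{equation}\label{eigen}
T=p-q,\qquad\cL=4pq+(2n-2)(p+q).
\end{equation}
The operators
\[
A_j^\pm=\tfrac14\cL\pm\big(j+\tfrac{n-1}2\big)T-j(j+n-1)
\]
thus act on $H(p,q)$ as $(p-j)(q+j+n-1)$ and $(q-j)(p+j+n-1)$, respectively. So $D=\prod_{0\le j\le d}A_j^+A_j^-$ annihilates $M_\omega$, and it is elliptic along $V$. This property is preserved by changes of coordinates and by conjugation with smooth positive densities. We may therefore apply Theorem \ref{general} in finitely many charts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}(b)]
We may assume that $\omega(t)\le\sqrt t$. Then all measures in $M_\omega$ have dimension at least $2n-2$, by Corollary 1.8 in \cite{AW}. Constants below depend only on $n$.

Let $\varrho$ be the Carnot--Carath\'eodory distance on $S$ and $\nabla_b$ the gradient along $V$. Balls of small radius $r$ have measure comparable to $r^{2n}$, and $\varrho(\zeta,\xi)\le C|\zeta-\xi|^{1/2}$. Fix a real smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. For $\lambda\ge1$ and every $b$, the kernel $k_\lambda$ of $\Pi_\lambda=\chi(\cL/\lambda^2)$ satisfies
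\begin{equation}\label{kernel}
|k_\lambda(\zeta,\xi)|+\lambda^{-1}|\nabla_bk_\lambda(\zeta,\xi)|\le C_b\lambda^{2n}(1+\lambda\varrho(\zeta,\xi))^{-b}.
\end{equation}
This follows from the Gaussian bounds for the heat kernel and its horizontal derivatives \cite{JS} and from the multiplier estimates in Section 3 of \cite{CKP}. For the gradient one factors out $e^{-\cL/\lambda^2}$.

\emph{Step 1: the factors.} Fix a large integer $K_0$. Choose a non-decreasing sequence of integers $K_j\to\infty$ and even integers $N_j$ such that
\[
N_{j+1}=2K_jN_j,\qquad K_j\le K_0+j,\qquad 2K_j^{10}\le\omega(N_j/2).
\]
Then $K_j=N_j^{o(1)}$. Put $\Lambda_j=K_j^4\sqrt{N_j}$ and $\lambda_j=K_j\Lambda_j$. We omit the index $j$ when it is fixed.

Take a smooth partition of unity $(\psi_i)$ on $\C P^{n-1}$ with bounded overlap and with $|\nabla\psi_i|\le C\sqrt N$, where $\psi_i$ is supported within distance $CN^{-1/2}$ of the line through $\zeta_i\in S$. Let $F_K(t)=\sum_{|m|<K}(1-|m|/K)e^{imt}$ be the Fej\'er kernel, and set
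\[
R_j(\zeta)=\frac1K+\Big(1-\frac1K\Big)\sum_i\psi_i(\zeta)F_K\big(N\arg\langle\zeta,\zeta_i\rangle\big).
\]
Then $1/K\le R_j\le K$. The frequencies of $R_j-1$, by which we mean the eigenvalues of $T$ occurring in it, are non-zero multiples of $N$ of modulus at most $(K-1)N$. On the support of $\psi_i$ we have $|\nabla_b\arg\langle\zeta,\zeta_i\rangle|\le CN^{-1/2}$. Hence $|\nabla_b\log R_j|\le CK^3\sqrt N=C\Lambda/K$. Define
\[
u_0=1,\qquad u_{j+1}=\Pi_{\lambda_j}(u_jR_j).
\]

\emph{Step 2: positivity.} We show by induction that $u_j>0$ and
\begin{equation}\label{ind}
|\log u_j(\zeta)-\log u_j(\xi)|\le10\log(1+x),\qquad x=\Lambda_j\varrho(\zeta,\xi).
\end{equation}
The corresponding difference for $\log R_j$ is at most $\min(2\log K,Cx/K)\le2\log(1+x)$, as $K$ is large. So $g=u_jR_j$ satisfies $|g(\xi)-g(\zeta)|\le12x(1+x)^{11}g(\zeta)$. Since $\Pi_\lambda1=1$, \eqref{kernel} gives
\[
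|u_{j+1}-g|\le Cg/K,\qquad|\nabla_bu_{j+1}|\le C\Lambda g .
\]
In particular $g/2\le u_{j+1}\le2g$, and
\[
|\log u_{j+1}(\zeta)-\log u_{j+1}(\xi)|\le\min\big(Cx,\ 10\log(1+x)+2\log K+\log4\big).
\]
For large $K$ this is at most $10\log(1+\sqrt Kx)$: use the first term when $x\le1$ and the second when $x\ge1$. As $\Lambda_{j+1}\ge\sqrt K\Lambda_j$, the induction is complete.

\emph{Step 3: the spectrum.} By induction, the frequencies of $u_j$ have modulus less than $N_j/2$. Since $\lambda_j\ge2\lambda_{j-1}$, we have $u_{j+1}-u_j=\Pi_{\lambda_j}(u_j(R_j-1))$. By \eqref{eigen}, each $(p,q)$ in the spectrum of this difference satisfies $|p-q|>N_j/2$ and $pq\le K_j^{10}N_j$. Hence $\min(p,q)\le2K_j^{10}\le\omega(p+q)$. It follows that $u_j\sigma$ converges weakly to a probability measure $\mu\in M_\omega$, and that $\mu-u_j\sigma$ has only frequencies of modulus greater than $N_j/2$.

\emph{Step 4: the dimension.} We use the Plancherel--P\'olya inequality: if a trigonometric polynomial $u$ has degree at most $N$ and the circle is divided into $N$ equal arcs $I$, then $\sum|I|\max_I|u|^{1/2}\le C\int|u|^{1/2}$. On each circle $\{e^{it}\zeta\}$ the function $R_j^{1/2}$ is $2\pi/N$--periodic, with mean at most $CK^{-1/2}\log K$. Therefore
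\[
\int u_{j+1}^{1/2}d\sigma\le CK_j^{-1/2}\log K_j\int u_j^{1/2}d\sigma,\quad\text{and so}\quad\int u_j^{1/2}d\sigma\le N_j^{-1/2+o(1)} .
\]
Fix a small $\epsilon>0$ and let $E_j=\{u_j>N_j^{1-\epsilon}\}$. Then $\int_{S\setminus E_j}u_j\,d\sigma\le N_j^{-\epsilon/2+o(1)}$. By \eqref{ind}, $u_j$ varies by a bounded factor on Euclidean balls of radius $\Lambda_j^{-2}=N_j^{-1-o(1)}$. As $\int u_j\,d\sigma=1$, the set $E_j$ is covered by $N_j^{2n-2+\epsilon+o(1)}$ such balls.

Let $E_j'$ be the $2N_j^{-1+\epsilon}$--neighbourhood of $E_j$. The measures $\mu$ and $u_j\sigma$ become equal when averaged over the rotations $e^{it}$ with the weight $F_{N_j/2}(t)$. This weight has mass $O(N_j^{-\epsilon})$ outside $|t|\le N_j^{-1+\epsilon}$. Hence
\[
\mu(S\setminus E_j')\le\int_{S\setminus E_j}u_j\,d\sigma+CN_j^{-\epsilon},
\]
which is summable in $j$. So $\mu$ is carried by $\liminf E_j'$, a set of dimension at most $(2n-2+\epsilon)/(1-\epsilon)$. It remains to intersect these sets over a sequence $\epsilon\to0$.
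\end{proof}

\begin{proof}[Proof of Theorem \ref{pluri}]
(a) The real and imaginary parts of $\mu$ are pluriharmonic, so let $\mu=\mu^+-\mu^-$ be real. It is enough to treat $\mu^+$, and we may assume that it is a probability measure. Apply Lemma \ref{walk} with $v=P[\mu^+]$ and $w=P[\mu^-]$. By its part (b) and by \eqref{harnack}, almost surely $w\circ g_j/v(Z_j)\to0$ locally uniformly. The function $v_j-w\circ g_j/v(Z_j)$ is pluriharmonic. Hence all limit points of $(v_j)$ lie in $\cP$, and $\limsup\Ent_\rho(v_j)\le\cE(\rho)$. Now use Lemma \ref{walk}(a) for a sequence of $\rho$ realizing the infimum in Lemma \ref{upper}. We obtain
\begin{equation}\label{growth}
\limsup_{r\to1}\frac{\log P[\mu^+](r\zeta)}{h(r)}\le\gamma_n\quad\text{for $\mu^+$--almost every }\zeta .
\end{equation}

By Theorem 1.7 in \cite{AW}, the projection of $|\mu|$ to $\C P^{n-1}$ is absolutely continuous. So $\mu=\int\mu_y\,dy$ and $\mu^\pm=\int\mu_y^\pm\,dy$, where $\mu_y$ lives on the circle $y$. Let $u=P[\mu]$. Averaging $\mu$ over the rotations $e^{it}$ with the classical Poisson kernel gives $u(r\,\cdot)\sigma$, since $|p-q|=p+q$ on the spectrum. Thus, for almost every $y$, the restriction of $u$ to the disc bounded by $y$ is the Poisson integral of $\mu_y$.

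At $\mu_y^+$--almost every $\zeta$, all small arcs $I$ centred at $\zeta$ satisfy $\mu_y^-(I)\le\frac12\mu_y^+(I)$. The Poisson kernel is a mixture of indicators of such arcs and of larger ones, and the latter contribute $O(1)$. So the Poisson integral of $\mu_y^+$ at $r\zeta$ is at most $2u(r\zeta)+O(1)\le2P[\mu^+](r\zeta)+O(1)$. By \eqref{growth}, $\mu_y^+(I)=O(|I|^{1-\gamma_n-\epsilon})$ for each $\epsilon>0$. Lemma \ref{slicing}, applied in local trivializations, gives (a).

(b) Fix $\rho$. For $v=u\in\cP$, the sequence $(u_j)$ is under $\QQ$ a Markov chain on the compact space $\cP$. It moves from $u$ to $u\circ\varphi_{\rho\xi}/u(\rho\xi)$ with probability $u(\rho\xi)\,d\sigma(\xi)$, and its transition operator preserves continuous functions.

Given $J$ and $\epsilon$, define $r$ by $h(r)=(1-\epsilon)Jh(\rho)$, and start the chain at a maximizer of $\Ent_r$. By \eqref{chain} and Lemma \ref{upper},
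\[
\frac1J\,\E_\QQ\sum_{j<J}\Ent_\rho(u_j)\ge\PP(|Z_J|\ge r)\,(1-\epsilon)\gamma_nh(\rho).
\]
Let $J\to\infty$, and let $\epsilon\to0$ so slowly that the probability tends to $1$. Any weak limit $\Theta$ of the averaged laws of $u_0,\dots,u_{J-1}$ is stationary and satisfies $\int\Ent_\rho\,d\Theta\ge\gamma_nh(\rho)$.

For the chain started from $\Theta$, Birkhoff's theorem shows that the averages $J^{-1}\sum_{j<J}\Ent_\rho(u_j)$ converge almost surely to a limit whose mean is at least $\gamma_nh(\rho)$. By \eqref{growth} and Lemma \ref{walk}(a), this limit is almost surely at most $\gamma_nh(\rho)$. Hence it equals $\gamma_nh(\rho)$. So there is $u=P[\mu]\in\cP$ with
\[
\lim_{r\to1}\frac{\log u(r\zeta)}{h(r)}=\gamma_n\quad\text{for $\mu$--almost every }\zeta .
\]

Let $\delta=2^{-j}$ and $E_j=\{\zeta:u((1-\delta)\zeta)>\delta^{-\gamma_n+\epsilon}\}$. The function $u((1-\delta)\,\cdot)$ has mean $1$, and by \eqref{harnack} it varies by a bounded factor on Euclidean balls of radius $\delta$. So $E_j$ is covered by $C\delta^{-(2n-1-\gamma_n+\epsilon)}$ such balls. Thus $\mu$ is carried by $\liminf E_j$, which has dimension at most $2n-1-\gamma_n+\epsilon$. Intersecting over $\epsilon\to0$ and using (a), we get (b).

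(c) The upper bound is in Lemma \ref{upper}. Starting from $f=1$, Lemma \ref{step} produces $N_j$--admissible polynomials $f_{[j]}$ with $N_j=2(C_0n^4)^j$. Put $t_j^2=1-1/N_j$. The function $\re f_{[j]}(z/t_j)$ lies in $\cP$, and so $\cE(t_j)\ge cj/(n\log n)$. Since $h(t_j)=\log N_j$, letting $j\to\infty$ gives
\[
\gamma_n\ge\frac{c}{n\log n\,\log(C_0n^4)} . \qedhere
\]
\end{proof}

\section{Examples}

\begin{example}\label{ex1}
Lebesgue measure on the plane $\{t=0\}\subset\R^k\times\R^l$ has dimension $k$ and is annihilated by $\sum\partial_{y_i}^2$. So Theorem \ref{general} fails for involutive $V$.
\end{example}

\begin{example}\label{ex2}
The spectrum of the measure built for Theorem \ref{dich}(b) has only finitely many points in any closed cone inside the open quadrant. The proof of Theorem 1.7 in \cite{AW}, applied to all such cones, shows that its wave front set annihilates the complex tangent spaces. Yet its dimension is $2n-2$. So the equation in Theorem \ref{general} cannot be replaced by the inclusion $\W(\mu)\subset V^\perp$.
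\end{example}

\begin{example}
Let $F$ be a holomorphic map of $\B$ into the unit disc, for instance an inner function, and let $|\alpha|=1$. The Clark measure $\sigma_\alpha$, defined by $P[\sigma_\alpha]=\re\frac{\alpha+F}{\alpha-F}$, is pluriharmonic. Hence $\dH(\sigma_\alpha)>2n-1-\frac1n$ for every $\alpha$.
\end{example}

Theorem \ref{pluri} leaves a factor $\log^2n$ between the two estimates of $\gamma_n$. One logarithm comes from Lemma \ref{flat}, and the other from the ratio of degrees in Lemma \ref{step}.

\begin{qu}
Is $n\gamma_n$ bounded away from zero? What is the value of $\gamma_2$?
\end{qu}

\end{document}
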